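\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Np}{N_{\mathrm{proj}}}

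\begin{document}

\title{Uniform bounds for thin sets over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field, and let $F(Y,X_1,\dots,X_n)$ be irreducible over $K$, of degree $d\ge2$ in $Y$. We prove that $F(y,x)=0$ is solvable in $K$ for only $O(B^{n-1+\ep})$ integral points $x$ of height at most $B$, unless the cover is obtained by setting a linear form in $X$ equal to a polynomial in one variable. In that case the exponent is $n-1+1/d+\ep$. The constants are independent of the coefficients of $F$, and nothing is assumed about singularities, separability or the characteristic. It follows that thin sets in $\PP^n(K)$ have $O(B^{n+\ep})$ points of height at most $B$, with the same uniformity. This is the exponent predicted by Serre, which was open in degrees $2$ and $3$. The main tool is a bound $O(B^\ep)$ for points on curves of positive genus in which only one coordinate is restricted.
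\end{abstract}

\maketitle

\section{Introduction}

How many points of bounded height in affine or projective space lift to a given finite cover? This is the basic case of the General Problem of Bucur, Cojocaru, Lal\'in and Pierce \cite{BCLP}, who treated smooth cyclic covers over $\F_q(T)$ by a sieve. We find the best possible general exponents over every global function field, with constants that do not depend on the coefficients of the cover.

Let $K$ be the function field of a smooth, projective, geometrically connected curve $C$ over $\F_q$, and let $p$ be its characteristic. Fix a place $\infty$, and let $\cO_K$ be the ring of functions regular away from $\infty$. For a place $v$ put $|x|_v=q^{-\deg v\cdot\ord_vx}$, and write $|x|=|x|_\infty$. The height on $\PP^n(K)$ is
\[
H(x_0:\dots:x_n)=\prod_v\max_i|x_i|_v .
\]
For $x\in K$ we put $H(x)=H(1:x)$ and $h(x)=\log_qH(x)$. In the model case, $\cO_K=\F_q[T]$ and $|x|=q^{\deg x}$.

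Throughout, $F\in K[Y,X_1,\dots,X_n]$ is an irreducible polynomial of total degree at most $D$, with $n\ge1$ and $d=\deg_YF\ge2$. We write $E=K(X)[Y]/(F)$ for its function field.

\medskip
\noindent\textbf{Problem.} \emph{Bound the quantities
\begin{align*}
N(F,B)&=\#\{x\in\cO_K^n:\ \max_i|x_i|\le B,\ F(y,x)=0\text{ for some }y\in K\},\\
\Np(F,B)&=\#\{x\in K^n:\ H(1:x)\le B,\ F(y,x)=0\text{ for some }y\in K\}
\end{align*}
for all $B\ge1$, independently of the coefficients of $F$.}
\medskip

The trivial bounds are $O(B^n)$ and $O(B^{n+1})$ respectively.

\subsection{Serre's question and the question of uniformity}
Over a number field, Cohen and Serre used the large sieve to save a factor of about $B^{1/2}$ over each trivial bound \cite[Ch.~13]{Ser}. Function field versions are due to Browning and Vishe \cite{BV} and to Bary-Soroker and Entin \cite{BE}. Serre \cite[p.~178]{Ser} asked whether
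\begin{equation}\label{serre}
\Np(F,B)\ll_F B^n(\log B)^c
\end{equation}
for some $c$. In the affine setting, the example $Y^2-X_1$ shows that the saving $B^{1/2}$ cannot be improved in general. Bonolis, Pierce and Woo \cite{BPW25} ask whether a full factor of $B$ can be saved for suitably nondegenerate $F$.

In their survey \cite{BPW26}, the same authors point out that no bound independent of the coefficients is known for thin sets of this kind. The difficulty is that $y$ is unrestricted. If the coefficients are large, $F$ may degenerate modulo every prime available to a sieve or to the determinant method. Over $\Z$, the case $F=Y^2-aX-c$ is already Rudin's problem on squares in arithmetic progressions \cite{Rud,BZ}.

\subsection{Main goals}
We have two aims over the field $K$:
\begin{enumerate}
\item[(I)] to identify the covers for which the saving in the affine problem can fall short of $B^{1-\ep}$, and to obtain that saving uniformly for all the others;
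\item[(II)] to deduce (I) from a uniform bound for points on curves.
\end{enumerate}

\subsection{Main results I: counting points in thin sets}
The exceptional covers are the following.

\begin{definition}\label{def:poly}
The polynomial $F$ is \emph{of polynomial type} over $K$ if $\psi(s)=\lambda(X)$ for some $s\in E$, some polynomial $\psi$ of degree $d$ over $K$, and some nonzero linear form $\lambda$ over $K$.
\end{definition}

\begin{theorem}[Integral Points in Thin Sets]\label{thm:affine}
Let $\ep>0$. For every $F$ we have
\begin{equation}\label{general}
N(F,B)\ll B^{n-1+1/d+\ep}.
\end{equation}
If $F$ is not of polynomial type, then
\begin{equation}\label{sharp}
N(F,B)\ll B^{n-1+\ep}.
\end{equation}
The implied constants depend only on $K,\infty,n,D$ and $\ep$.
\end{theorem}

\begin{theorem}[Rational Points in Thin Sets]\label{thm:proj}
Let $\ep>0$.
\begin{enumerate}
\item[(i)] For every $F$ we have $\Np(F,B)\ll_{K,n,D,\ep}B^{n+\ep}$. In particular, every thin subset of $\PP^n(K)$ has $O(B^{n+\ep})$ points of height at most $B$.
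\item[(ii)] An integral subvariety of $\PP^N_K$ of dimension $n$ and degree $d\ge2$ has $O_{K,N,d,\ep}(B^{n+\ep})$ points of height at most $B$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Uniform Hilbert Irreducibility]\label{cor:hit}
The polynomial $F(Y,x)$ is irreducible of degree $d$ for all but $O_{K,\infty,n,D,\ep}(B^{n-1/2+\ep})$ of the points $x\in\cO_K^n$ with $\max_i|x_i|\le B$.
\end{corollary}

We compare these statements with earlier work. Let $\ell$ be prime, and let $F_0\in\F_q[T][X_0,\dots,X_n]$ be a form of degree $m$ divisible by $\ell$. The main theorem of \cite{BCLP} bounds the number of integral $x$ with $\max_i|x_i|\le B$ at which $F_0(x)$ is an $\ell$-th power by $O_{F_0}(B^{n+1/(n+2)+\ep})$. It assumes that $F_0$ is nonsingular, $p\nmid 2m$ and $\ell\mid q-1$. Theorem \ref{thm:affine} gives $O_{q,m,n,\ep}(B^{n+\ep})$ whenever $F_0$ is not itself an $\ell$-th power.

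The strongest general result, valid over all global fields, is that of Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV}. They prove \eqref{serre} for $d\ge4$, and obtain the exponent $n-1+2/\sqrt d$ for $d=2,3$. Their affine theorem requires the leading weighted form of $F$ to be absolutely irreducible, and it is uniform only when the size of $y$ is restricted. Over $\Q$, Heath-Brown and Pierce \cite{HBP} proved \eqref{serre} for smooth cyclic covers of large dimension, and \cite{BPW25} reaches the affine exponent $n-1+1/(n+1)+\ep$ for a wide class of $F$.

Part (ii) of Theorem \ref{thm:proj} is the uniform dimension growth conjecture over $K$. It was known for $d\ge4$, while for $d=3$ the known exponent was $n-1+2/\sqrt3+\ep$; see \cite{PS,BCK}. Huang and Liu \cite{HL} have recently announced the cubic case over number fields.

\begin{remark}
The polynomials $Y^d-X_1$ and $Y^d-X_1X_2^{d-1}$ show that the exponents in Theorem \ref{thm:affine} are optimal. Moreover, $B^\ep$ cannot be replaced in \eqref{sharp} by a power of $\log B$, as was observed over $\Z$ in \cite{BPW26}. Indeed, let $q$ be odd, let $c\in\F_q[T]$ be the product of all primes up to a given degree, and take $F=Y^2-X_1^2-c$ and $B=|c|$. The factorizations of $c$ supply more than $(\log B)^A$ values of $x_1$, for any fixed $A$ and large $c$.

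For a \emph{fixed} cover of degree $2$ or $3$ we obtain the exponent in \eqref{serre}, but not the logarithmic factor. Our method does not apply to number fields.
\end{remark}

\subsection{Main results II: a uniform bound for curves}
The preceding results rest on the case $n=1$. The genus of $E$ will mean $h^1(\cO)$ of its regular projective model over $K$. This model need not be smooth.

\begin{theorem}[Points on Curves with One Small Coordinate]\label{thm:curves}
Let $n=1$ and $\ep>0$.
\begin{enumerate}
\item[(i)] If $E$ has positive genus, then $\Np(F,B)\ll B^\ep$.
\item[(ii)] If $F$ is not of polynomial type, then $N(F,B)\ll B^\ep$.
\item[(iii)] If $F$ is of polynomial type, then $N(F,B)\ll B^{1/d+\ep}$.
\end{enumerate}
The implied constants depend only on $K,\infty,D$ and $\ep$.
\end{theorem}

Taking $F=Y^2-aX-c$ in (iii) gives the function field analogue of Rudin's conjecture, up to $B^\ep$. The bound in (i) cannot be replaced by a constant, even for non-isotrivial curves of genus at least two \cite{CUV}. The closest earlier result is due to Glas and Hochfilzer \cite{GH}, following Heath-Brown \cite{HB}. They prove the bound $B^\ep$ for smooth curves of genus one when $p>3$ and all coordinates of the point have height at most $B$.

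To prove the theorem, we regard points as sections of a surface over $\F_q$, and measure the size of the curve by an intersection number $\kappa$. If $\kappa\ll\log B$, the argument behind Brumer's rank bound \cite{Bru} confines the sections to lattices of rank $o(\log B)$. We then count them by sphere packing in residue classes, an idea of Helfgott and Venkatesh \cite{HV}. If $\kappa$ is larger, a symmetric differential forces all the points to satisfy a differential equation of bounded degree. This technique goes back to Bogomolov \cite{Bog}, and Vojta \cite{Voj} applied it to B\"uchi's problem. In characteristic $p$ the differential equation yields a descent by Frobenius, in the spirit of Samuel \cite{Sam}. The point of our argument is that the two ranges of $\kappa$ meet, and that $O(\log(1/\ep))$ descents suffice however large the coefficients are.

\subsection{Outline of the paper}
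Section \ref{sec:prelim} contains elementary lemmas. In \S\ref{sec:tri} we carry out the two arguments on the surface, and in \S\ref{sec:descent} we iterate them to prove Theorem \ref{thm:curves}. In \S\ref{sec:lines} we study when the restriction of $F$ to a line is of polynomial type. The remaining results are deduced in \S\ref{sec:complete}.

\section{Preliminaries on function field arithmetic}\label{sec:prelim}

We write $B=q^b$, and we may always assume that $b$ is large. Implied constants depend only on $K,\infty,\ep$ and on the bounds in force for dimensions and degrees. \emph{Bounded} means $O(1)$ in this sense.

We use B\'ezout's theorem freely. In particular, images and preimages of varieties of bounded degree under maps of bounded degree have bounded degree. A nonzero polynomial of bounded degree in $n$ variables has $O(B^{n-1})$ zeros in $\cO_K^n$ of size at most $B$, and hence is nonzero at some integral point of bounded size. Since the class group is finite, every point of $\PP^n(K)$ has \emph{reduced coordinates}: these lie in $\cO_K$, generate one of finitely many fixed ideals, and satisfy $\max_i|x_i|\ll H(x)$.

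Fix $T\in\cO_K\setminus K^p$, and put $\partial=d/dT$. The kernel of $\partial$ is $K^p$. For a polynomial or rational function $\Phi$ over $K$, we write $\Phi^\partial$ for its derivative when $\partial$ acts on the coefficients alone. For each $j\ge0$, every $x\in K$ has a unique expansion
\begin{equation}\label{frob}
x=\sum_{0\le i<p^j}T^ix_i^{p^j},\qquad x_i\in K.
\end{equation}
We put $x^{(j)}=(x_i)_i$, and define $P^{(j)}$ for a vector $P$ coordinatewise. Up to the order of the coordinates, $(P^{(j)})^{(1)}=P^{(j+1)}$. When $j=1$, differentiating \eqref{frob} gives an invertible triangular system. Thus the $x_i^p$ are fixed $K$-linear combinations of $x,\partial x,\dots,\partial^{p-1}x$. As $h(\partial x)\le2h(x)+O(1)$, it follows that for every $j$
\begin{equation}\label{frobheight}
h(x_i)\ll_j h(x)+1 .
\end{equation}

\begin{lemma}\label{lem:places}
A set of places of total degree $O(b)$ has $O(b/\log b)$ elements. If $w\ll b/\log b$, then $\Z^w$ contains $O(B^\ep)$ vectors $(m_i)$ with $\sum|m_i|\ll b$.
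\end{lemma}

\begin{proof}
Only $O(\sqrt b)$ places have degree below $\frac12\log_qb$, which gives the first claim. The number of vectors with $\sum|m_i|\le M$ is at most $2^w\binom{M+w}{w}$. For $M\ll b$ this is $\exp(O(b\log\log b/\log b))$.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $V\subset\A^N_K$ be integral, of degree at most $D$, but not geometrically integral. Then some polynomial of degree at most $D$ vanishes on $V(K)$ but not on $V$.
\end{lemma}

\begin{proof}
Let $V_1$ be an irreducible component of $V_{\overline K}$, with its reduced structure. The components are conjugate, so $V_1$ contains $V(K)$. The polynomials of degree at most $D$ vanishing on $V_1$ define $V_1$ as a set and generate its ideal at the generic point, as one sees from generic projections. Expand them in a $K$-basis of $\overline K$. The resulting polynomials over $K$ vanish on $V(K)$. If they all vanished on $V$, then $V_{\overline K}$ would be irreducible and generically reduced, and $V$ would be geometrically integral.
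\end{proof}

On a geometrically integral curve $\Gamma\subset\A^N_K$, at least one coordinate $z$ is \emph{separating}, meaning that $K(\Gamma)/K(z)$ is finite and separable.

\begin{lemma}\label{lem:descent}
Let $\Gamma\subset\A^N_K$ be a geometrically integral curve of bounded degree, with a separating coordinate $z$. Let $\Phi\in K[Z,Z']$ be nonzero and of bounded degree. As $P$ runs over the points of $\Gamma(K)$ with $\Phi(z(P),\partial z(P))=0$, the points $P^{(1)}$ lie on a bounded number of curves of bounded degree.
\end{lemma}

\begin{proof}
We may discard a bounded number of points. We may therefore assume that $\Phi$ is irreducible, involves $Z'$, and has a coefficient equal to $1$. Differentiating the equation gives
\begin{equation}\label{diffPhi}
\Phi^\partial+\Phi_Z\,\partial z+\Phi_{Z'}\,\partial^2z=0
\end{equation}
at each of our points.

Suppose that $\Phi_{Z'}=0$. Then $\Phi,\Phi^\partial,\Phi_Z\in K[Z,Z'^p]$. If $\Phi$ divided $\Phi^\partial+Z'\Phi_Z$, it would divide both $\Phi^\partial$ and $\Phi_Z$. Both would then vanish, and $\Phi$ would be a $p$-th power. So $\Phi$ and $\Phi^\partial+Z'\Phi_Z$ are coprime, and the number of points is bounded.

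Now suppose that $\Phi_{Z'}\ne0$. Each coordinate $w$ satisfies on $\Gamma$ an irreducible equation $G(z,w)=0$ of bounded degree, separable in $w$. Discard the bounded number of points at which $\Phi_{Z'}$ or one of the $\partial G/\partial w$ vanishes. By \eqref{diffPhi} and the derivatives of the equations $G=0$, the derivative of the vector $(P,\partial z(P))$ is a fixed rational function of that vector, of bounded degree. The same then holds for $\partial P,\dots,\partial^{p-1}P$, and hence for the $p$-th powers of the coordinates of $P^{(1)}$. Since $(P,\partial z(P))$ lies on a curve of bounded degree, so does $P^{(1)}$.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $\psi$ be a rational function over $K$ of bounded degree $e\ge1$. Let $\cA\subset K$ be a set whose elements satisfy
\[
h(s)\ll b,\qquad \psi(s)\in\cO_K,\qquad |\psi(s)|\le B .
\]
If $\psi$ has only one pole in $\PP^1(\overline K)$, and this pole is $K$-rational, then $|\cA|\ll B^{1/e+\ep}$. Otherwise $|\cA|\ll B^\ep$.
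\end{lemma}

\begin{proof}
Write $\psi=\psi_1/\psi_0$, with coprime binary forms of degree $e$, scaled so that some coefficient is $1$. We may assume that $|\cA|\ge2e+1$. The values of $\psi$ at $2e+1$ points of $\cA$ give linear equations that determine $(\psi_0,\psi_1)$ up to a scalar. By Cramer's rule, all coefficients have height $h\ll b$.

In the first case, a M\"obius transformation of height $O(b)$ makes $\psi$ a polynomial $c\prod_i(s-\alpha_i)$. Let $S$ consist of $\infty$ and the zeros and poles of its nonzero coefficients. Put $R_\infty=B$, put $R_v=1$ for $v\ne\infty$, and let $\rho_v=(R_v/|c|_v)^{1/e}$. Let $s\in\cA$. For $v\notin S$ we have $|s|_v\le1=\rho_v$. For $v\in S$, after extending $|\cdot|_v$ to $\overline K$, we have $|s-\alpha_i|_v\le\rho_v$ for some $i=i(v)$. By Lemma \ref{lem:places}, there are $e^{|S|}\ll B^\ep$ choices for these indices. Two elements with the same indices satisfy $|s-s'|_v\le\rho_v$ for all $v$. Since $\prod_v\rho_v=B^{1/e}$, the difference $s-s'$ lies in the Riemann--Roch space of a fixed divisor of degree at most $b/e$. That space has at most $qB^{1/e}$ elements.

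In the second case, let $S$ consist of $\infty$, the primes dividing the fixed ideals used for reduced coordinates, and the zeros and poles of the nonzero coefficients and of the resultant of $\psi_0,\psi_1$. Over a splitting field $K'$, the form $\psi_0$ is an $S$-unit times a product of linear forms $\lambda_i$. Each $\lambda_i$ is $s_0$ or $s_1-\alpha_is_0$, with $\alpha_i$ integral outside $S$.

Write $s\in\cA$ in reduced coordinates as $s_1/s_0$. At a place outside $S$, the values of $\psi_0$ and $\psi_1$ are coprime, and their quotient $\psi(s)$ is integral. So $\psi_0(s_0,s_1)$ is a unit there. Hence the divisor of $\lambda_i(s_0,s_1)\in K'$ is supported on the $O(b/\log b)$ places above $S$, and it has $O(b)$ zeros and poles, counted with multiplicity. By Lemma \ref{lem:places}, there are $O(B^\ep)$ possibilities for the tuple of values $\lambda_i(s_0,s_1)$. This tuple determines $(s_0,s_1)\in K^2$, because either two of the $\lambda_i$ are independent or some $\alpha_i\notin K$.
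\end{proof}

\section{Derivation of the fundamental trichotomy}\label{sec:tri}

This section proves the following statement.

\begin{proposition}\label{prop:tri}
Let $\Gamma\subset\A^N_K$ be a geometrically integral curve of bounded degree. Let $u$ be a nonconstant coordinate on $\Gamma$, and $z$ a separating coordinate. Let $\ep>0$, and let $\cA$ be a set of smooth $K$-points of $\Gamma$ with $h(u(P))\le b$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] there is a nonzero $\Phi\in K[Z,Z']$ of bounded degree with $\Phi(z(P),\partial z(P))=0$ for all $P\in\cA$;
\item[(ii)] $|\cA|\ll B^\ep$;
\item[(iii)] $K(\Gamma)=K(s)$, where $h(s(P))\ll b$ for all but at most two $P\in\cA$.
\end{enumerate}
\end{proposition}

\subsection{The surface and its invariants}
We may assume that $\cA$ is nonempty. Let $\widetilde\Gamma$ be the regular projective model of $\Gamma$. Its genus $g$ is bounded, and so are the degrees $\nu$ and $\mu$ of the functions $u$ and $z$. Let $g_0$ be the genus of $C$.

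View $K(u)$ as the function field of $C\times\PP^1$. Let $\cX$ be the minimal resolution \cite{Lip} of the normalization of $C\times\PP^1$ in $K(\Gamma)$. This is a smooth projective surface over $\F_q$, with morphisms $f:\cX\to C$ and $u:\cX\to\PP^1$. The generic fibre of $f$ is $\widetilde\Gamma$, and each $P\in\cA$ extends to a section $\sigma$ of $f$. In particular, every fibre of $f$ has a component of multiplicity one.

We compute intersection numbers and Betti numbers $\beta_i$ on $\overline\cX=\cX\otimes\overline\F_q$. For the standard facts on surfaces in characteristic $p$ we refer to \cite{Bad}. Let $\omega$ be the canonical class, $\ff$ the class of a geometric fibre of $f$, and $L=u^*(\infty)$. Then $L$ and $\ff$ are nef, and
\begin{gather*}
L^2=\ff^2=0,\qquad L\cdot\ff=\nu,\qquad \omega\cdot\ff=2g-2,\\
\sigma\cdot\ff=1,\qquad \sigma\cdot L=h(u(P))\le b,\qquad \sigma^2+\omega\cdot\sigma=2g_0-2 .
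\end{gather*}
We put
\[
\kappa=\omega\cdot L,\qquad \kappa^+=\max(\kappa,1).
\]
This one number controls the other invariants of $\cX$.

\begin{lemma}\label{lem:invariants}
We have $\kappa\ge-3\nu$ and $\beta_1\ll1$. Moreover $|\omega^2|$, $|c_2(\cX)|$ and $\beta_2$ are $O(\kappa^+)$.
\end{lemma}

\begin{proof}
Put $M=L+\ff$. We first show that $\omega+3M$ is nef. If not, Mori's cone theorem \cite{Mor} gives an integral curve $\Theta$ with $-3\le\omega\cdot\Theta<0$ and $(\omega+3M)\cdot\Theta<0$. Then $M\cdot\Theta=0$, so $\Theta$ is an exceptional curve of the resolution. As $\omega\cdot\Theta<0$, it is a $(-1)$-curve, contrary to minimality. Intersecting $\omega+3M$ with $L$ and with itself now gives
\[
\kappa\ge-3\nu,\qquad \omega^2\ge-6(\kappa+2g-2)-18\nu .
\]

For an integer $t>\kappa^+/\nu$ we have $(\omega-t\ff)\cdot L<0$, so $\omega-t\ff$ has no sections. The direct image of the canonical bundle under $f$ has rank $g$. Hence $h^0(\omega)\le gt$, and $\chi(\cO_\cX)\le1+h^0(\omega)\ll\kappa^+$.

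A general fibre generates an abelian subvariety of dimension at most $g$ in the Albanese variety. The map from $\overline\cX$ to the quotient contracts the fibres, so it factors through $C$. Thus $\beta_1\le2g+2g_0$, and $c_2=2-2\beta_1+\beta_2$ is bounded below by a constant. Noether's formula $12\chi(\cO_\cX)=\omega^2+c_2$ now bounds both $\omega^2$ and $c_2$ from above by $O(\kappa^+)$. The bound for $\beta_2$ follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tri}: the case of large $\kappa$}
Suppose that $\kappa\ge C_0b$, where $C_0$ is a sufficiently large constant. We show that (i) holds.

Let $\Omega=\Omega^1_{\cX/\F_q}$, and let $Q$ be the polar divisor of $z$ on $\widetilde\Gamma$. Since $z$ is separating, $dT\wedge dz\ne0$. So we have an injection
\[
\mathcal E=\cO\,dT\oplus\cO(-2Q)\,dz\longrightarrow\Omega|_{\widetilde\Gamma}.
\]
Its determinant vanishes on an effective divisor $R$ of degree $2g-2+2\mu$. Therefore
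\begin{equation}\label{sandwich}
\mathcal E\subset\Omega|_{\widetilde\Gamma}\subset\mathcal E(R).
\end{equation}

Let $\mathfrak d$ be the largest multiple of the place $\infty$ whose degree $\delta$ is at most $\kappa/(4\nu)$. For an integer $m\ge1$ put $J=mL-f^*\mathfrak d$. The bundle $\Sym^2\Omega$ has rank $3$ and first Chern class $3\omega$. By Riemann--Roch and Lemma \ref{lem:invariants},
\begin{align*}
\chi(\Sym^2\Omega\otimes\cO(J))
&=\tfrac14(5\omega^2-15c_2)+\tfrac32(J^2+J\cdot\omega)\\
&=O(\kappa)+\tfrac32\bigl(m\kappa-2m\nu\delta-(2g-2)\delta\bigr)
\ \ge\ \tfrac34m\kappa-O(\kappa),
\end{align*}
with constants independent of $m$. Fix a bounded $m$ for which this is positive and $m\nu>2g-2+4\mu$.

By Serre duality, $H^2$ of this bundle is dual to $H^0((\Sym^2\Omega)^\vee\otimes\cO(\omega-J))$. By \eqref{sandwich}, the restriction of the latter bundle to $\widetilde\Gamma$ embeds in a sum of three line bundles of degree at most $4\mu+2g-2-m\nu<0$. So $H^2=0$, and there is a nonzero section
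\[
\tau\in H^0(\cX,\Sym^2\Omega\otimes\cO(J)).
\]
For $P\in\cA$, the pullback $\sigma^*\tau$ is a section of $(\Omega^1_C)^{\otimes2}\otimes\sigma^*\cO(J)$. This line bundle has degree at most $4g_0-4+mb-\delta$, which is negative if $C_0$ is large. Hence $\sigma^*\tau=0$.

Write $\tau=\tau_2\,dz^2+\tau_1\,dz\,dT+\tau_0\,dT^2$, with $\tau_i\in K(\Gamma)$. By \eqref{sandwich}, the poles of the $\tau_i$ on $\widetilde\Gamma$ are bounded by $2R+mL|_{\widetilde\Gamma}$, a divisor of bounded degree. For all but a bounded number of $P\in\cA$, the equation $\sigma^*\tau=0$ reads
\[
\tau_2(P)\,(\partial z(P))^2+\tau_1(P)\,\partial z(P)+\tau_0(P)=0 .
\]
Take the norm of $\tau_2Z'^2+\tau_1Z'+\tau_0$ from $K(\Gamma)$ to $K(z)$, and clear denominators. This gives a nonzero polynomial $\Phi$ of bounded degree, which vanishes at $(z(P),\partial z(P))$ with a bounded number of exceptions. Multiplying by $Z-z(P)$ for each exception proves (i).

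\subsection{A rank bound}
For the rest of this section, $\kappa<C_0b$. Let $n_v$ be the number of irreducible components of a geometric fibre of $f$ above the place $v$. The next lemma adapts Brumer's argument \cite[Prop.~6.9]{Bru} to the surface $\cX$.

\begin{lemma}\label{lem:rank}
We have $\sum_v(n_v-1)\deg v\ll b$. The divisors defined over $\F_q$ that are orthogonal to $L$ and to all geometric fibre components span a subspace of $\Num(\overline\cX)\otimes\R$ of dimension $O(b/\log b)$.
\end{lemma}

\begin{proof}
Let $l\ne p$ be prime, and let $U\subset H^2(\overline\cX,\Q_l(1))$ be spanned by $L$ and the fibre components. By Zariski's lemma, $U$ is nondegenerate, of dimension $2+\sum_v(n_v-1)\deg v$. Since $\beta_2\ll b$, the first claim follows.

For $t\in C(\F_{q^k})$, let $m_t$ be the number of geometric components of the fibre $\cX_t$ that are defined over $\F_{q^k}$. The $k$-th power of Frobenius has trace $2+\sum_t(m_t-1)$ on $U$. Let $a_k$ be its trace on $U^\perp$. As $\beta_1=\beta_3\ll1$, the Lefschetz formula and Deligne's theorem \cite{Del} give
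\[
\#\cX(\F_{q^k})=q^{2k}+q^k\sum_t(m_t-1)+q^ka_k+O(q^{3k/2}).
\]
Each fibre has a component of multiplicity one, so $h^0(\cO_{\cX_t})=1$ and $h^1(\cO_{\cX_t})=g$; see \cite[\S9.1]{Liu}. Its Picard scheme then has dimension $g$, so its first Betti number is at most $2g$. Hence
\begin{equation}\label{fibrecount}
\#\cX_t(\F_{q^k})=m_tq^k+O(q^{k/2}).
\end{equation}
Sum this over the $q^k+O(q^{k/2})$ points $t$, and compare the two counts. We obtain $a_k\ll q^{k/2}$.

The eigenvalues of Frobenius on $U^\perp$ have absolute value $1$. Let $r$ be the multiplicity of the eigenvalue $1$. The Fej\'er kernel $\sum_{|k|<w}(1-|k|/w)\xi^k$ is nonnegative on $|\xi|=1$, and equals $w$ at $\xi=1$. Summing it over the eigenvalues gives
\[
rw\le\beta_2+2\sum_{0<k<w}|a_k|\ll b+q^{w/2}.
\]
Taking $w=\lfloor\log_qb\rfloor$, we find that $r\ll b/\log b$. The divisors in the statement have Frobenius-invariant classes in $U^\perp$. Numerically independent divisors have independent classes, so the lemma follows.
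\end{proof}

\subsection{Proof of Proposition \ref{prop:tri}: the case of small $\kappa$}
By the Hodge index theorem, the negative of the intersection form is a Euclidean inner product on the orthogonal complement of $L$ and $\ff$ in $\Num(\overline\cX)\otimes\R$. Write $\Theta^\perp$ for the projection of a class $\Theta$ to this complement. Then
\begin{equation}\label{hodge}
\Theta_1\cdot\Theta_2=\frac{(\Theta_1\cdot L)(\Theta_2\cdot\ff)+(\Theta_1\cdot\ff)(\Theta_2\cdot L)}{\nu}-\langle\Theta_1^\perp,\Theta_2^\perp\rangle .
\end{equation}
Lemma \ref{lem:invariants} gives $\|\omega^\perp\|^2\ll b$. For $P\in\cA$, adjunction and \eqref{hodge} give
\[
\|\sigma^\perp\|^2=\frac{2\,\sigma\cdot L}{\nu}-(2g_0-2)+\omega\cdot\sigma\le O(b)+\|\omega^\perp\|\,\|\sigma^\perp\| .
\]
Therefore
\begin{equation}\label{radius}
\|\sigma^\perp\|\ll\sqrt b .
\end{equation}

Call two of our sections \emph{similar} if they have the same intersection number with $L$ and meet the same component of every fibre. By Lemmas \ref{lem:rank} and \ref{lem:places}, there are $O(B^{\ep/4})$ similarity classes.

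\medskip
\noindent\emph{The case $g\ge1$.} We claim that $\sigma^2\le2g_0$ for every section. Suppose not. Then $\sigma$ is nef and $\omega\cdot\sigma<0$, so $\overline\cX$ is birationally ruled over some curve. Since $\sigma^2>0$, that curve is rational or is dominated by $\sigma$, so its genus is at most $g_0$. Thus $\chi(\cO_\cX)\ge1-g_0$. Also $h^0(\omega-\sigma)=0$, because $(\omega-\sigma)\cdot\sigma<0$. Riemann--Roch gives
\[
h^0(\sigma)\ge\chi(\cO_\cX)+\sigma^2+1-g_0\ge2 .
\]
But $H^0(\widetilde\Gamma,\cO(P))=K$ when $g\ge1$, so $h^0(\sigma)=1$. This proves the claim.

Put $\eta=\ep/4$, and choose a place $v$ of degree $\lceil\eta b\rceil$. Subdivide each similarity class according to the point at which $\sigma$ meets the fibre above $v$. By \eqref{fibrecount}, this produces $O(bB^\eta)$ subclasses. Distinct sections $\sigma,\sigma'$ in one subclass satisfy $\sigma\cdot\sigma'\ge\eta b$. Hence
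\[
\|\sigma^\perp-\sigma'^\perp\|^2=-(\sigma-\sigma')^2\ge2\eta b-4g_0\ge\eta b .
\]
By Lemma \ref{lem:rank}, the vectors $\sigma^\perp$ from one subclass lie in an affine space of dimension $O(b/\log b)$. By \eqref{radius} and a comparison of volumes, their number is at most
\[
\bigl(1+O(\eta^{-1/2})\bigr)^{O(b/\log b)}\ll B^{\ep/4}.
\]
Altogether $|\cA|\ll bB^{3\ep/4}$, and (ii) holds.

\medskip
\noindent\emph{The case $g=0$.} If no two sections are similar, then (ii) holds. Otherwise, let $P_0\ne P_1$ give similar sections $\sigma_0,\sigma_1$. Choose $s\in K(\Gamma)$ with divisor $P_0-P_1$ on $\widetilde\Gamma$. Then $K(\Gamma)=K(s)$. On $\cX$, the divisor of $s$ is $\sigma_0-\sigma_1$ plus a vertical divisor orthogonal to all fibre components. There are no multiple fibres, so Zariski's lemma gives
\[
\operatorname{div}s=\sigma_0-\sigma_1+f^*\mathfrak e
\]
for a divisor $\mathfrak e$ on $C$. Intersecting with $L$ shows that $\deg\mathfrak e=0$. After multiplying $s$ by an element of $K^*$, we may take $\mathfrak e$ from a fixed finite set of representatives for $\operatorname{Pic}^0(C)$. For $P\ne P_0,P_1$, pulling back along $\sigma$ gives $h(s(P))\le\sigma\cdot\sigma_1+O(1)$. This is $O(b)$ by \eqref{hodge} and \eqref{radius}. So (iii) holds, and Proposition \ref{prop:tri} is proved. \qed

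\section{Frobenius descent and the proof of Theorem \ref{thm:curves}}\label{sec:descent}

Let $\cA$ be the set of pairs $P=(x,y)\in K^2$ such that $F(y,x)=0$ and $x$ is counted in the part of Theorem \ref{thm:curves} under consideration. In every part, $h(x)\le b$. Put $\theta=0$ in parts (i) and (ii), and $\theta=1/d$ in part (iii). We must show that $|\cA|\ll B^{\theta+\ep}$.

\begin{proposition}\label{prop:iterate}
Let $j\ge0$. After removing $O_j(B^{\theta+\ep})$ points from $\cA$, the points $P^{(j)}$ lie on $O_j(1)$ integral curves of degree $O_j(1)$.
\end{proposition}

\begin{proof}
For $j=0$ take the curve $F=0$. Assume the statement for $j$, and let $\Gamma$ be one of the curves. By \eqref{frob}, we may regard $x$ and $y$ as polynomial functions on $\Gamma$. We may assume that $\Gamma$ is geometrically integral, that $F(y,x)$ vanishes on $\Gamma$, and that $x$ is nonconstant on $\Gamma$. Otherwise $\Gamma$ carries only $O_j(1)$ of our points, by Lemma \ref{lem:integral} and B\'ezout's theorem. We also remove the singular points of $\Gamma$.

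Now $E\subset K(\Gamma)$, and one of the coordinates $x_i$ in \eqref{frob} is nonconstant on $\Gamma$. By \eqref{frobheight}, we may apply Proposition \ref{prop:tri} with $u=x_i$, with $b$ replaced by a constant multiple of itself, and with $\ep$ reduced accordingly.

In case (i) of that proposition, Lemma \ref{lem:descent} places the points $P^{(j+1)}$ on $O_j(1)$ curves of degree $O_j(1)$. In case (ii), we remove the $O_j(B^\ep)$ points on $\Gamma$.

In case (iii), $E$ is rational by L\"uroth's theorem. So we are in part (ii) or (iii) of the theorem, and the values of $x$ are integral. Write $x=\psi(s)$, where $\psi$ has degree $e$ with $d\le e\ll_j1$. By Lemma \ref{lem:rational}, $\Gamma$ carries $O_j(B^\ep)$ of our points, unless $\psi$ has a single pole and that pole is $K$-rational. In the latter case, $x$ has a single pole on the rational field $E$, of degree one. Hence $x$ is a polynomial in some generator of $E$, and $F$ is of polynomial type. Then $\theta=1/d$, and Lemma \ref{lem:rational} gives $O_j(B^{1/e+\ep})=O_j(B^{\theta+\ep})$ points. We remove these, which completes the induction.
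\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Fix $j$ with $2/p^j\le\ep$. By Proposition \ref{prop:iterate}, it suffices to count the $x$ with $h(x)\le b$ for which $x^{(j)}$ lies on a given curve of bounded degree. Indeed, each $x$ occurs with at most $d$ values of $y$.

Put $t=\lfloor2b/p^j\rfloor+1$. By \eqref{frobheight}, the coordinates of $x^{(j)}$ have a bounded number of poles of degree $t$. We can therefore fix a bounded set of places $v\ne\infty$ of degree $t$ such that each $x^{(j)}$ is integral at one of them.

Fix such a place $v$. The $v$-integral points of our curve reduce to a curve of bounded degree over the residue field, so they occupy $O(q^t)$ residue classes. If $x^{(j)}\equiv\tilde x^{(j)}\pmod v$, then \eqref{frob} gives $\ord_v(x-\tilde x)\ge p^j$. Since $h(x-\tilde x)\le2b<p^jt$, this forces $x=\tilde x$. So the number of $x$ is $O(q^t)=O(B^\ep)$.
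\end{proof}

\section{Restriction to lines}\label{sec:lines}

In this section $n\ge2$, and $F$ is absolutely irreducible. Let $a=(a_2,\dots,a_n)$ and $c=(c_2,\dots,c_n)$ be indeterminates, and put
\[
G(Y,t)=F(Y,\,t,\,a_2+c_2t,\,\dots,\,a_n+c_nt).
\]
This is the restriction of $F$ to the generic line. By Gauss's lemma it is irreducible over $K(a,c)$, and its function field is $E(a)$. The curve $G=0$ is geometrically irreducible by Bertini's theorem \cite[Thm.~6.3]{Jou}. Some partial derivative of $F$ is nonzero, so one of $G_Y,G_t$ is nonzero. The curve is therefore geometrically reduced as well, and $G$ is absolutely irreducible.

Definition \ref{def:poly} makes sense over any field. We need two facts about it.

\begin{proposition}\label{prop:generic}
If $G$ is of polynomial type over $K(a,c)$, then $F$ is of polynomial type over $K$.
\end{proposition}

In characteristic $p$, a Zariski dense set of specializations of $G$ can be of polynomial type although $G$ is not. This happens for $F=Y^2+Y+X_1X_2$ when $p=2$ and $c_2$ is a square. The second fact says that such specializations form a thin set.

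\begin{proposition}\label{prop:special}
There is a nonzero $\Delta\in K[a,c]$ of bounded degree with the following properties. Let $w\in K^{2n-2}$ be a value of $(a,c)$ with $\Delta(w)\ne0$, and let $G_w$ be the specialization of $G$.
\begin{enumerate}
\item[(i)] The polynomial $G_w$ is absolutely irreducible, of degree $d$ in $Y$.
\item[(ii)] Suppose that $G$ is not of polynomial type over $K(a,c)$. Then there is $\varphi\in K(a,c)\setminus K(a,c)^p$, of bounded degree and independent of $w$, that is defined at $w$ and satisfies $\varphi(w)\in K^p$ whenever $G_w$ is of polynomial type over $K$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:generic}}
Let $\pi:\cY\to\PP^n_K$ be the normalization of $\PP^n_K$ in $E$, and write $\cO(1)$ for $\pi^*\cO(1)$. We first show that
\begin{equation}\label{h0}
h^0(\cY,\cO(1))=n+d .
\end{equation}
This is the classical computation for varieties of sectional genus zero (compare \cite{Fuj}). We include it because $K$ is imperfect.

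Cut $\cY$ successively by hyperplanes with indeterminate coefficients. This gives varieties $\cY_n\supset\cY_{n-1}\supset\dots\supset\cY_1$ over a purely transcendental extension $k$ of $K$, with $\cY_n=\cY_k$. A generic hyperplane section is a localization of a vector bundle over the variety being cut. So each $\cY_i$ is integral and normal. By hypothesis, the preimage of a generic line is rational. Thus $\cY_1\cong\PP^1_k$, with $\cO(1)$ of degree $d$. The field $H^0(\cY_i,\cO)$ embeds in $H^0(\cY_1,\cO)$, so it equals $k$.

Enlarge $k$ so that it contains the coefficients of a generic pencil of hyperplanes. The generic member of this pencil on $\cY_2$ is again the preimage of a generic line. Hence $\cY_2$ is a rational surface over $k$. Now $H^1(\cO)$ is a birational invariant of regular projective surfaces, and $H^1(\cY_2,\cO)$ injects into the corresponding group of a resolution. So $H^1(\cY_2,\cO)=0$.

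For $j\ge0$ consider the exact sequences
\[
0\to\cO_{\cY_i}(-j-1)\to\cO_{\cY_i}(-j)\to\cO_{\cY_{i-1}}(-j)\to0 .
\]
When $i=2$, the restriction map on $H^0$ is surjective. So $H^1(\cY_2,\cO(-j-1))$ injects into $H^1(\cY_2,\cO(-j))$, and all these groups vanish. Let $i\ge3$, and assume the same vanishing on $\cY_{i-1}$. Then $H^1(\cY_i,\cO(-j-1))$ surjects onto $H^1(\cY_i,\cO(-j))$. These groups vanish for large $j$ by the lemma of Enriques--Severi--Zariski, and hence for all $j\ge0$. In particular $H^1(\cY_i,\cO)=0$, which gives
\[
h^0(\cY_i,\cO(1))=1+h^0(\cY_{i-1},\cO(1))\qquad(2\le i\le n).
\]
Since $h^0(\cY_1,\cO(1))=d+1$, we obtain \eqref{h0}.

Next consider the valuation of $K(X)$ given by the total degree. The degree in $t$ on $K(a,c,t)=K(X)(a)$ is its Gauss extension with respect to the variables $a$. By hypothesis, the degree in $t$ has ramification index $d$ in $E(a)$. Gauss extensions preserve value groups, so the total degree has ramification index $d$ in $E$. Thus it extends uniquely to $\deg:E^*\to\frac1d\Z$, and the residue field remains $K(\PP^{n-1})$. For $0\le j\le d$ put
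\[
V_j=\{\xi\in E:\ \xi\text{ is integral over }K[X],\ \deg\xi\le j/d\}.
\]
Then $V_d=H^0(\cY,\cO(1))$. By uniqueness of the extension, the $i$-th coefficient of the characteristic polynomial of $\xi\in V_j$ is a polynomial in $X$ of degree at most $ij/d$. Moreover $\deg\Nm\xi=d\deg\xi$. In particular, the elements of $V_0$ are algebraic over $K$, so $V_0=K$.

Let $\xi_1,\xi_2\in V_j\setminus V_{j-1}$, and let $\rho\in K(\PP^{n-1})$ be the residue of $\xi_1/\xi_2$. Then $\rho^d$ is the residue of $\Nm\xi_1/\Nm\xi_2$, which is a quotient of two forms of degree $j$. If $j<d$, then $\rho$ must be constant, so $\dim V_j/V_{j-1}\le1$. If $j=d$, take $\xi_2=X_1$. Then $\rho$ is a linear form divided by $X_1$, so $\dim V_d/V_{d-1}\le n$.

These bounds give $\dim V_d\le1+(d-1)+n$. By \eqref{h0}, they are all equalities. So there is an element $s\in V_1\setminus V_0$. Its characteristic polynomial has coefficients in $K$, except for the last, which has degree exactly one in $X$. This is a relation $\psi(s)=\lambda(X)$, as required. \qed

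\subsection{Proof of Proposition \ref{prop:special}}
Consider the affine space of polynomials $G'(Y,t)$ of degree at most $D$. Let $U$ be the set of absolutely irreducible $G'$ of degree $d$ in $Y$. Let $U_1\subset U$ consist of those that are of polynomial type over an algebraically closed field containing their coefficients.

Let $G'\in U_1$, with $\psi(s)=t$. The element $s$ generates the function field, and its pole is the only place above $t=\infty$. So $s$ is unique up to $s\mapsto\alpha s+\beta$. Write $s=R(Y,t)/\rho(t)$, with $\deg_YR<d$ and with $\rho$ monic of least degree. The degrees of $R$ and $\rho$ are bounded. Indeed, $t$ and $Y$ are rational functions of $s$ of bounded degree, so the change of basis between the powers of $Y$ and the powers of $s$ has entries of bounded degree in $t$.

We normalize $s$ as follows. Choose $\alpha$ so that the leading coefficient of $R$, for the lexicographic order with $Y>t$, is $1$. Choose $\beta$ so that the coefficient of $Y^0t^{\deg\rho}$ in $R$ is $0$. Let $\gamma(G')$ be the vector of coefficients of the resulting $R$ and $\rho$. By uniqueness, a polynomial $G'\in U_1$ with coefficients in a field $k$ is of polynomial type over $k$ if and only if $\gamma(G')$ has entries in $k$.

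By Chevalley's theorem, $U$, $U_1$ and the graph of $\gamma$ are constructible over $\F_p$. A map with constructible graph is piecewise a $p^e$-th root of a rational map \cite[\S3.2]{Mar}. We may thus partition $U\setminus U_1$ and $U_1$ into finitely many pieces, depending only on $p,d,D$, with two properties. Each piece is defined by polynomial equations and one condition $\Delta_0\ne0$. On each piece of $U_1$, the entries of $\gamma^{p^e}$ are polynomials divided by powers of $\Delta_0$.

Let $\Delta=\Delta_0(G)$, for the piece containing $G$. If $\Delta(w)\ne0$, then $G_w$ lies in the same piece, which proves (i). If $G\notin U_1$, then no such $G_w$ is of polynomial type, and (ii) holds with $\varphi=T$.

Finally, suppose that $G\in U_1$ is not of polynomial type over $K(a,c)$. Then some entry $\gamma_i(G)$ lies outside $K(a,c)$. We can write $\gamma_i(G)^{p^e}=\varphi^{p^{e'}}$, with $0\le e'<e$ and $\varphi\in K(a,c)\setminus K(a,c)^p$. The denominator of $\varphi$ divides a power of $\Delta$, and $\varphi(w)=\gamma_i(G_w)^{p^{e-e'}}$. This lies in $K^p$ whenever $G_w$ is of polynomial type over $K$. \qed

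\section{Completing the proofs of the main results}\label{sec:complete}

\subsection{Proof of Theorem \ref{thm:affine}}
The case $n=1$ is contained in Theorem \ref{thm:curves}, so let $n\ge2$. Suppose first that $F$ is not absolutely irreducible. By Lemma \ref{lem:integral} and elimination of $Y$, the points counted lie on a hypersurface of bounded degree, and $N(F,B)\ll B^{n-1}$. We may therefore assume that $F$ is absolutely irreducible.

Choose $c\in\cO_K^{n-1}$ of bounded size such that $\Delta(a,c)$ is a nonzero polynomial in $a$. Each point counted by $N(F,B)$ has the form $(t,a+tc)$, where $t\in\cO_K$ and $a\in\cO_K^{n-1}$ have size $O(B)$. There are $O(B^{n-2})$ values of $a$ with $\Delta(a,c)=0$, and together they contribute $O(B^{n-1})$. By Proposition \ref{prop:special}(i) and Theorem \ref{thm:curves}, each other value of $a$ contributes $O(B^{1/d+\ep})$. This proves \eqref{general} for all $n$.

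Now suppose that $F$ is not of polynomial type. By Proposition \ref{prop:generic}, we have a function $\varphi$ as in Proposition \ref{prop:special}(ii). We choose $c$ so that, in addition, $\varphi_c(a)=\varphi(a,c)$ is not a $p$-th power in $K(a)$. To see that this is possible, note that
\[
\frac{\partial\varphi_c}{\partial a_i}=\frac{\partial\varphi}{\partial a_i}(a,c),\qquad
\varphi_c^\partial=\varphi^\partial(a,c)+\sum_i\frac{\partial\varphi}{\partial c_i}(a,c)\,\partial c_i .
\]
Since $\varphi$ is not a $p$-th power, one of these expressions is a nonzero rational function of $a$, $c$ and $\partial c$, regarded as independent variables. Put $c_i=\xi_i^p+T\zeta_i^p$, so that $\partial c_i=\zeta_i^p$. The map $(\xi,\zeta)\mapsto(c,\partial c)$ is a dominant polynomial map. Both conditions on $c$ therefore hold whenever a certain nonzero polynomial of bounded degree does not vanish at $(\xi,\zeta)$. So we may take $\xi,\zeta$ integral and of bounded size.

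Write $\varphi_c=\varphi_1/\varphi_0$ in lowest terms. The polynomial $\varphi_0(a)Y^p-\varphi_1(a)$ is irreducible and has bounded degree. Applying \eqref{general} to it, we find that $\varphi_c(a)\in K^p$ for only $O(B^{n-2+1/p+\ep})$ values of $a$ with $\Delta(a,c)\ne0$. Each of these contributes $O(B^{1/d+\ep})$. For every other $a$ with $\Delta(a,c)\ne0$, the restriction of $F$ to the line is not of polynomial type. Such a line contributes $O(B^\ep)$, by Theorem \ref{thm:curves}(ii). In total,
\[
N(F,B)\ll B^{n-1}+B^{n-2+1/p+1/d+2\ep}+B^{n-1+\ep}.
\]
Since $1/p+1/d\le1$ and $\ep$ is arbitrary, this proves \eqref{sharp}. \qed

\subsection{Proof of Theorem \ref{thm:proj}}
Let $e$ be the degree of $F$ in $X$, and put
\[
F^*(Y,X_0,\dots,X_n)=X_0^eF(Y,X_1/X_0,\dots,X_n/X_0).
\]
This polynomial is irreducible, of degree at most $2D$, and its function field is $E(X_0)$. The total degree on $K(X_0,\dots,X_n)$ extends to $E(X_0)$ as the degree in $X_0$, which takes integer values. A relation $\psi(s)=\lambda(X)$ would force $\deg s=1/d$. So $F^*$ is not of polynomial type. (The same argument applies to the polynomial $Y^\ell-F_0$ of the introduction.) Using reduced coordinates and \eqref{sharp} in $n+1$ variables, we obtain
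\[
\Np(F,B)\le N(F^*,O(B))\ll B^{n+\ep}.
\]
A thin set is contained in the union of a hypersurface and finitely many sets of this kind. A hypersurface has $O(B^n)$ points of height at most $B$. This proves (i).

For (ii), let $V$ be the subvariety. Its Chow form has bounded degree. So there are linear forms $\lambda_0,\dots,\lambda_n$, with integral coefficients of bounded size, that have no common zero on $V$. They define a finite map $V\to\PP^n$ of degree $d$. Its fibres have at most $d$ points, and it increases heights by at most a bounded factor. The points with $\lambda_0=0$ contribute $O(B^n)$. As $d\ge2$, some homogeneous coordinate divided by $\lambda_0$ lies outside $K(\lambda_1/\lambda_0,\dots,\lambda_n/\lambda_0)$. Its irreducible equation has total degree at most $d$, and (i) applies to that equation. \qed

\subsection{Proof of Corollary \ref{cor:hit}}
The leading coefficient of $F$ in $Y$ vanishes at $O(B^{n-1})$ of the points $x$. Away from its zeros, consider for $0<k<d$ the variety of pairs consisting of $x$ and a monic factor of $F(Y,x)$ of degree $k$. This variety has bounded degree, and its projection to $\A^n$ has finite fibres. The components that do not dominate $\A^n$ contribute $O(B^{n-1})$ values of $x$. On a dominant component, some coefficient of the factor lies outside $K(X)$, because $F$ is irreducible. Applying \eqref{general} to the irreducible equation of that coefficient gives $O(B^{n-1/2+\ep})$ values of $x$. \qed

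\end{document}
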